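\documentclass[a4paper,10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ov}{\mathcal{O}}
\newcommand{\length}{\operatorname{length}}

\title{The probability of a real scheme.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to logarithmic factors in the exponent, the probability that a Kostlan random real plane curve of degree $d$ has a prescribed arrangement of ovals. If $\ell$ is the least degree in which the arrangement is realized by an algebraic curve, this probability is $\exp\big(-\frac{\ell^4}{d}(\log d)^{O(1)}\big)$, provided that $\ell$ lies between $\sqrt d$ and $d$ and stays a power of $\log d$ away from both. The same law holds for an arbitrary family of arrangements. It therefore gives the rate of rarefaction of every topological property of plane curves whose least degree is in this range.
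\end{abstract}

\section*{Introduction}
Let $F$ be a real form of degree $d$ in three variables which defines a nonsingular curve. Its real locus $Z_F\subset\RP^2$ consists of \emph{ovals}, that is circles bounding discs, and of one more component if $d$ is odd. A \emph{real scheme} is an isotopy class of closed one-dimensional submanifolds of $\RP^2$. It is determined by the inclusions between its ovals and by its \emph{parity}, which is odd if there is a one-sided component and even otherwise. We write $\deg S$ for the least degree of a nonsingular real algebraic curve with real scheme $S$. To compute the function $\deg$ is to solve the part of Hilbert's sixteenth problem which concerns plane curves, see \cite{wil}.

The random version of this problem was proposed by Sarnak, see \cite{ll,sw}. In terms of the Kostlan measure $\mu_d$, recalled below, its basic question is the following.
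\begin{center}
How likely is a random curve of degree $d$ to have a given real scheme?
\end{center}
The theorems on exponential rarefaction give partial answers. Gayet and Welschinger \cite{gwexp} showed that the probability of the curves with the maximal number of ovals is $O(e^{-cd})$. In dimension one, Ancona \cite{anc} showed that a random real branched covering of degree $d$ has $\ell\geq\sqrt d\log d$ real critical points with probability $O(e^{-c\ell^2/d})$. Diatta and Lerario \cite{dl} found a general reason for such statements: outside an event of probability $d^{O(1)}e^{-c\ell^2/d}$, a random hypersurface is isotopic to one of degree $\ell$. Their method was extended in \cite{bkl,anc2,anc3}. In the other direction, the barrier method \cite{ns,gwlow} shows that every fixed arrangement appears as a part of a random curve, and it has been pushed to nests of depth of order $\log\log d$ in \cite{bk}.

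Our main theorem says that, for plane curves, the true exponent is $\ell^4/d$, and that it is attained by every single scheme of degree $\ell$.

\begin{thm}\label{main}
There are absolute constants $A$ and $d_0$ with the following property. Let $d\geq d_0$, let $\mathcal S$ be a nonempty set of real schemes of the same parity as $d$, and let $\ell=\min_{S\in\mathcal S}\deg S$. If $\sqrt d\,(\log d)^A\leq\ell\leq d\,(\log d)^{-A}$, then
$$\exp\Big(-\frac{\ell^4}{d}(\log d)^{A}\Big)\leq\mu_d\big\{F:\ \text{the scheme of }Z_F\text{ belongs to }\mathcal S\big\}\leq\exp\Big(-\frac{\ell^4}{d}(\log d)^{-A}\Big).$$
The upper bound also holds for all larger $\ell$.
\end{thm}

Thus the degree of a scheme and its probability determine each other up to logarithms. For instance, let $1/2<\theta<1$. The probability that $Z_F$ is not isotopic to any curve of degree less than $d^{\theta}$ is $\exp(-d^{4\theta-1+o(1)})$, whereas \cite{dl} gives the upper bound $\exp(-d^{2\theta-1+o(1)})$.

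The range of $\ell$ is optimal up to logarithms: typical curves have schemes of degree $O(\sqrt{d\log d})$ by \cite{dl}, and schemes of degree greater than $d$ never occur. We do not determine the correct powers of $\log d$, and our proof is limited to curves in the plane.

\paragraph{The Kostlan measure.} The measure $\mu_d$ is the law of $F=\sum_{|\alpha|=d}\xi_\alpha\sqrt{d!/\alpha!}\,X^\alpha$, where the $\xi_\alpha$ are independent standard Gaussian variables \cite{ko}. Almost every $F$ is nonsingular. The norm $\|F\|=(\sum\xi_\alpha^2)^{1/2}$ is invariant under $O(3)$, and $|F(X)|\leq\|F\|\,|X|^d$ for all $X\in\C^3$.

\paragraph{An example: many deep nests.} A \emph{nest of depth $h$} is a family of $h$ ovals, each inside the previous one. By Propositions \ref{nests} and \ref{model}, the least degree of a curve having $m$ nests of depth $h$ in disjoint discs is $h\sqrt m$, up to logarithms. When this number is in the range of Theorem \ref{main}, a random curve contains such nests with probability
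$$\exp\Big(-\frac{m^2h^4}{d}(\log d)^{O(1)}\Big).$$

\paragraph{About the proof.} We first show that the example is the general case: $\deg S$ equals, up to logarithms, the largest value $w(S)$ of $h\sqrt m$ among the families of nests contained in $S$. The construction behind this fact also gives the lower bound in Theorem \ref{main}.

The main work is the upper tail of $w$. It cannot be obtained by truncating $F$ and appealing to its distance from the discriminant. Indeed, one almost singular point spoils the truncation in degree $\ell$, and such a point appears with probability $e^{-O(\ell^2/d)}$. At the probabilities that we consider, $Z_F$ can be extremely close to a curve with multiple components.

We therefore sort the points of $\RP^2$ according to how nearly $F$ vanishes there to a high order, and we select among the nearly multiple points a maximal family which imposes independent conditions on $F$. This family is small with very high probability. By maximality, all the nearly multiple points lie locally near a curve $\{q=0\}$ of low degree. There we can replace $F$ by its remainder modulo a power of $q$, which has low degree in one variable. The remainder need not have the same ovals as $F$. However, by the Poincar\'e--Lelong formula, the two functions have on average the same number of zeros on the translates of an auxiliary curve, and this is enough to count nests.

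The use of the Poincar\'e--Lelong formula for rarefaction comes from \cite{gwexp,anc}, and the comparison with lower degree from \cite{dl}. Our auxiliary curves are found by the Borsuk--Ulam theorem, as in the polynomial ham sandwich theorem \cite{st,guth}.

\paragraph{Organization of the paper.} Section \ref{secschemes} compares $\deg S$ with $w(S)$. Section \ref{seccount} shows how to count the ovals of a function by means of an approximating polynomial. Section \ref{secdeep} contains the Gaussian estimate for nearly multiple points and the resulting local count. Theorem \ref{main} is proved in Section \ref{secproof}.

\section{Real schemes and their degree}\label{secschemes}

\subsection{Background}
The letters $C$ and $c$ denote positive absolute constants, which may change from line to line. The degree $d$ is always assumed to be large.

\begin{defn}
An \emph{$(m,h)$-system} is a family of $m$ nests of depth $h$ whose outermost ovals bound disjoint discs. The ovals of a nest need not be consecutive in the ambient curve. For a real scheme $S$, we denote by $w(S)$ the maximum of $h\sqrt m$ over the $(m,h)$-systems contained in $S$. We put $w(S)=1$ if $S$ has no ovals.
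\end{defn}

A nonsingular curve of degree $k$ has at most $k^2$ ovals, and its nests have depth at most $k/2$. An oval is \emph{non-empty} if it surrounds another oval. We use the following weak form of Arnold's inequalities.

\begin{thm}[\cite{arn,wil}]\label{arnold}
A nonsingular real plane curve of even degree $\kappa$ has at most $\kappa^2/4$ non-empty ovals.
\end{thm}

\subsection{Curves which cross many annuli}
B\'ezout's theorem does not immediately bound the number of deep nests, because an auxiliary curve through a point of a nest may close up inside the nest (compare \cite{ok}). We get around this as follows. A Jordan curve in an annulus is \emph{essential} if it is not contractible there. A real polynomial $P$ \emph{crosses} a compact annulus in $\R^2$ if it has a zero on every essential Jordan curve of the annulus.

\begin{lemma}\label{borsuk}
Let $A_1,\dots,A_N\subset\R^2$ be compact annuli, and let $V$ be a space of real polynomials of finite dimension greater than $N$. There is a nonzero $P\in V$ such that, for each $i$, either $P$ crosses $A_i$, or $P$ is positive on one essential Jordan curve of $A_i$ and negative on another.
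\end{lemma}
\begin{proof}
Put $a_i(P)=\max(0,\sup_\gamma\min_\gamma P)$, where $\gamma$ runs over the essential Jordan curves of $A_i$. This is a continuous function of $P$. By the Borsuk--Ulam theorem, some $P\neq0$ satisfies $a_i(P)=a_i(-P)$ for all $i$. If the common value is zero, then $P$ crosses $A_i$. If it is positive, the second alternative holds.
\end{proof}

A \emph{sign nest of depth $t$} of $P$ is a family of $t+1$ disjoint nested Jordan curves on which $P$ is alternately positive and negative. If the second alternative of Lemma \ref{borsuk} holds for $t$ disjoint nested annuli, then these annuli contain a sign nest of depth $t$. If $P$ has $u$ sign nests of depth $t$ in disjoint discs, then every nearby nonsingular curve contains a $(u,t)$-system.

\begin{prop}\label{nests}
If a nonsingular real curve of degree $k$ contains an $(m,h)$-system, then $mh^2\leq C_0k^2$, where $C_0$ is absolute. In particular $w(S)\leq C\deg S$.
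\end{prop}
\begin{proof}
A generic line meets at most $k$ ovals. So it meets more than half of the ovals in at most $2k/h$ nests, and these nests contribute at most $2kh\leq k^2$ to $mh^2$. We take this line as the line at infinity. At the price of halving $h$, we may then assume that the system lies in $\R^2$. We may also assume $h\geq5$ and $m\geq4$.

In each nest choose five disjoint nested annuli, each containing in its interior at least $h/10$ ovals of the nest as essential curves. Let $\kappa$ be the least even integer with $(\kappa+1)(\kappa+2)/2>5m$. Then $\kappa(\kappa-1)\leq10m$, so that $\kappa\leq2m$ and $\kappa^2/4\leq3m$. Apply Lemma \ref{borsuk} to the $5m$ annuli and to the polynomials of degree at most $\kappa$.

Let $u$ be the number of nests in which $P$ crosses no annulus. A generic perturbation of $P$ of degree $\kappa$ has a $(u,5)$-system, hence at least $4u$ non-empty ovals. Theorem \ref{arnold} gives $u\leq3m/4$. Therefore $P$, and every small translate of $P$, has a zero on each of at least $mh/40$ ovals of the curve. A generic translate has no component in common with the curve, so $mh/40\leq k\kappa\leq k\sqrt{12m}$.
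\end{proof}

\begin{prop}\label{cross}
There is an absolute integer $t_0$ with the following property. Consider $m$ disjoint discs in $\R^2$, each containing $t_0$ disjoint nested annuli. Let $a,b$ be positive integers with $t_0m\leq ab\leq2t_0m$. Then some $P\neq0$ with $\deg_yP\leq a$ and $\deg_xP\leq b$ crosses an annulus in each of at least $m/2$ of the discs.
\end{prop}
\begin{proof}
We may assume that $a\leq b$ and that the discs lie in $\{|y|<1\}$. Take $P$ from Lemma \ref{borsuk}, and let $u$ be the number of discs in which it crosses no annulus. Let $T_r$ be the Chebyshev polynomial of degree $r=\lceil b/a\rceil$. Then $P(x,T_r(y))$ has degree at most $3b$, and it has $ru$ sign nests of depth $t_0$ in disjoint discs. By Proposition \ref{nests}, $rut_0^2\leq9C_0b^2$. Hence $ut_0^2\leq9C_0ab\leq18C_0t_0m$, and any $t_0\geq36C_0$ will do.
\end{proof}

\subsection{Drawing a scheme}
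The next lemma uses a recursive folding, a device familiar from circuit layout (see for instance \cite{val}).

\begin{lemma}\label{grid}
Let $w=w(S)$. The ovals of $S$ can be drawn as disjoint simple closed paths of the grid $\Z^2$ in a square of side $Cw\log^2(2w)$.
\end{lemma}
\begin{proof}
The \emph{height} of an oval is the largest depth of a nest in which it is outermost. The ovals of height exactly $h$ bound disjoint discs, so there are at most $w^2/h^2$ of them. Hence at most $2w^2/h$ ovals have height at least $h$.

Represent the ovals by circles centred on a horizontal axis. As a point moves along the axis, the number of circles around it describes a path $\gamma$ from $0$ to $0$ with steps $\pm1$. A subpath $\pi$ corresponds to a vertical strip. Its \emph{tangle} is the part of the picture in this strip, without the $2\min\pi$ outer strands, which run straight through. If $\pi$ is a concatenation of subpaths $\pi_i$, its tangle is obtained by adding $\min\pi_i-\min\pi$ horizontal strands above and below the tangle of each $\pi_i$ and placing the results side by side.

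For $s\geq0$, cut $\gamma$ each time it reaches a multiple of $3^s$ different from the last multiple visited. This gives $n_s$ pieces, each of oscillation at most $2\cdot3^s$. For $s\geq1$ each piece is a union of pieces of stage $s-1$. A piece which goes up by $3^s$ enters at least $3^s/2$ ovals of height at least $3^s/2$. So there are at most $8w^2/9^s$ such pieces, as many which go down, and at most one other. Let $J$ be the least integer with $3^J>w$. Then $n_J=1$, and $n_s\leq25w^2/9^s$ for $s\leq J$.

We draw the tangles of stage $s$ on the grid, in rectangles of common height $H_s$ and total length $L_s$, with the ends of the strands on the vertical sides. For $s=0$ the pieces are single steps, so we can take $H_0\leq C$ and $L_0\leq Cw^2$.

To draw a piece of stage $s$, take the drawings of its subpieces and add the horizontal strands. The height becomes $H=H_{s-1}+C3^s$. Join consecutive drawings by connectors of length $CH$, in which the strands are shifted vertically one at a time. Now fold the long rectangle into the shape of an S: cut it into three equal parts, give the middle one a half-turn, stack them, and reconnect the strands by nested U-turns. The isotopy class of the tangle is unchanged, and
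$$H_s\leq3H_{s-1}+C3^s,\qquad L_s\leq\tfrac13L_{s-1}+Cn_{s-1}H_s.$$
Thus $H_s\leq C(s+1)3^s$ and $3^sL_s\leq C(s+1)^2w^2$. Taking $s=J$ proves the lemma.
\end{proof}

We now pass from a drawing to an equation by polynomial approximation, in the spirit of \cite{ls}.

\begin{prop}\label{model}
For every real scheme $S$ there is a form $G$ of degree $k\leq Cw(S)\log^2(2w(S))$, of the same parity as $S$, with the following properties. We have $|G|\leq2$ on $S^2$, and every form $H$ of the same parity with $\|H-G\|_{C^1(S^2)}\leq c$ has real scheme $S$. In particular $\deg S\leq Cw(S)\log^2(2w(S))$.
\end{prop}
\begin{proof}
Let $N$ be the side of the square in Lemma \ref{grid}. Round all the corners of the drawing by a fixed smooth model, and place it in a fixed small cap around the north pole of $S^2$. Add the antipodal image, and add the equator if $S$ is odd. The resulting curve has a tubular neighbourhood of width $c/N$.

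Composing the signed distance to this curve with a cutoff gives a function $g:S^2\to[-1,1]$, even or odd according to the parity of $S$, which vanishes exactly on the curve and satisfies
$$|\nabla g|\leq CN,\qquad|\nabla^2g|\leq CN^2,\qquad|g|+N^{-1}|\nabla g|\geq c.$$
Let $G$ be the convolution of $g$ with the Jackson kernel of degree $k$ on $S^2$. Convolution preserves parity and commutes with infinitesimal rotations. Hence $|G-g|+N^{-1}|\nabla(G-g)|\leq CN/k$. Take $k$ of the right parity and of size $C'N$, with $C'$ large, and homogenize $G$ with powers of $|X|^2$. For $H$ as in the statement, zero is a regular value of $g+t(H-g)$ for all $t\in[0,1]$. This gives the isotopy.
\end{proof}

\section{Counting ovals with an approximating polynomial}\label{seccount}
We write $\Delta(z,r)\subset\C^2$ for the closed polydisc of centre $z$ and radius $r$. In this section $\eps$ is smaller than an absolute constant, and $v$ is a uniform random vector in $[-\eps,\eps]^2$. The function $f$ is holomorphic near $\Delta(0,4)$ and real on $\R^2$, and it is a local equation of a nonsingular real projective curve. The \emph{ovals of $f$} are the ovals of this curve.

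\subsection{Small values}
\begin{defn}
Let $1\leq\sigma\leq\eps^{-1/2}$. A holomorphic function $\varphi$ is \emph{$(\eps,\sigma)$-tame} at $x\in[-3,3]^2$ if
$$\sup_{\Delta(x,1)}|\varphi|\leq\eps^{-\sigma}\qquad\text{and}\qquad\sup_{\Delta(x,\eps)}|\varphi|\geq\eps^{\sigma}.$$
\end{defn}

The first part of the next lemma is a variant of Cartan's estimate.

\begin{lemma}\label{cartan}
\begin{enumerate}
\item Let $\varphi$ be $(\eps,\sigma)$-tame at $x$, and let $z\in\Delta(x,10\eps)$. For every $u\geq2$, we have $|\varphi(z+v)|\geq\eps^{C\sigma u^2}$ outside an event of probability $C\sigma u\eps^{u-1}$. In particular $\E\log^2|\varphi(z+v)|\leq C\sigma^2\log^2\eps$.
\item If $f$ is $(\eps,\sigma)$-tame at $x$, then at most $C\sigma$ ovals of any one nest of $f$ meet the square $x+[-3\eps,3\eps]^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\psi$ be holomorphic on $\{|t|\leq1/2\}\subset\C$. Assume that $|\psi|\leq\eps^{-\lambda}$, and that $|\psi(t_*)|\geq\eps^{\lambda}$ for some $|t_*|\leq\eps$, where $\lambda\geq1$. By Jensen's formula, $\psi$ has at most $C\lambda$ zeros $a_i$ in the disc $\{|t|<\sqrt\eps\}$. Divide $\psi$ by their Blaschke product in this disc, and apply Harnack's inequality to the logarithm of the modulus of the quotient. We get
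\begin{equation}\label{onevar}
|\psi(t)|\geq\eps^{C\lambda}\prod_i|t-a_i|\qquad\text{for }|t|\leq20\eps.
\end{equation}

(1) Choose $z^*\in\Delta(x,\eps)$ with $|\varphi(z^*)|\geq\eps^\sigma$, and apply \eqref{onevar} to $\varphi(\cdot,z_2^*)$. Outside an event of probability $C\sigma\eps^{u-1}$, the point $z_1+v_1$ is at distance at least $\eps^u$ from the zeros, and then $|\varphi(z_1+v_1,z_2^*)|\geq\eps^{C\sigma u}$. Now repeat the argument in the second variable, with $\lambda=C\sigma u$.

(2) By (1), there are real points $a^\pm$, within $\eps$ of $x\pm(6\eps,6\eps)$ in each coordinate, with $|f(a^\pm)|\geq\eps^{C\sigma}$. The rectangle $R$ with opposite corners $a^\pm$ contains the given square. An oval which meets the square either meets $\partial R$ or lies in $R$. The ovals of the nest which lie in $R$ all meet one segment, joining $a^+$ to a point inside the innermost of them. So all the ovals in question meet the union of five segments of length at most $20\eps$, each starting at $a^+$ or $a^-$. By Jensen's formula as above, $f$ has at most $C\sigma$ zeros on each segment.
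\end{proof}

\subsection{An averaged B\'ezout inequality}
Let $M$ be a sufficiently large absolute constant, let $1\leq\sigma\leq\eps^{-1/4}$, and let $Y\subset[-3,3]^2$ be a Borel set.

\begin{defn}\label{approx}
A real polynomial $g$ \emph{approximates $f$ along $Y$} if $|g|\leq\exp(\eps^{-1/2})$ on $\Delta(0,4)$ and if, for every $x\in Y$, the function $f$ is $(\eps,\sigma)$-tame at $x$ and $|f-g|\leq\eps^{M\sigma}$ on $\Delta(x,2\eps)$.
\end{defn}

In this case $g$ is $(\eps,\eps^{-1/2})$-tame at every point of $Y$.

\begin{prop}\label{bezout}
Let $g$ approximate $f$ along $Y$, and let $P\neq0$ be a real polynomial of degree at most $\eps^{-1/2}$. Suppose that, for almost every $v$, the polynomials $g$ and $P(\cdot-v)$ have at most $\beta$ common zeros in $\C^2$, counted with multiplicity. Then
$$\E\,\#\{x\in Y:\ f(x)=P(x-v)=0\}\leq\beta+1.$$
\end{prop}
\begin{proof}
Let $\Gamma=\{P=0\}\subset\C^2$. Choose a smooth function $\chi:\C^2\to[0,1]$, equal to $1$ on $Y$, supported in $\bigcup_{x\in Y}\Delta(x,2\eps)$, with second derivatives bounded by $C\eps^{-2}$. For almost every $v$, neither $f$ nor $g$ vanishes identically on a component of $\Gamma+v$. The Poincar\'e--Lelong formula on $\Gamma+v$ then gives
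$$\sum_{(\Gamma+v)\cap\{f=0\}}\chi\ -\sum_{(\Gamma+v)\cap\{g=0\}}\chi=\frac i\pi\int_{\Gamma+v}\log\Big|\frac fg\Big|\,\partial\bar\partial\chi,$$
where the sums are taken with multiplicities. The first sum bounds the number to be estimated, and the second is at most $\beta$. It remains to bound the expectation of the integral.

Fix $z\in\Gamma$. Let $U=\big|\log|f/g|(z+v)\big|$ if $z+v\in\operatorname{supp}\chi$, and $U=0$ otherwise. We may assume $z\in\Delta(x,3\eps)$ for some $x\in Y$. By Lemma \ref{cartan}(1) with $u=10$, we have $|f(z+v)|\geq\eps^{C\sigma}$ outside an event of probability $\eps^{17/2}$. Since $M$ is large, $U\leq\eps^4$ outside this event. On the event itself we use the Cauchy--Schwarz inequality and the second moment bounds for $f$ and $g$. This gives
$$\E U\leq\eps^4+C\eps^{17/4}\eps^{-1/2}|\log\eps|\leq\eps^3.$$
The area of $\Gamma\cap\Delta(0,4)$ is at most $C\deg P$. So the expectation of the integral is at most $C\eps^{-2}\eps^{-1/2}\eps^3\leq1$ in absolute value.
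\end{proof}

\begin{prop}\label{robust}
Let $g$ approximate $f$ along $Y$, with $\deg_xg\leq\nu$ and $\deg_yg\leq\nu'$, where $1\leq\nu'\leq\nu$.
\begin{enumerate}
\item If $Y$ contains an $(m,h)$-system of ovals of $f$, with $h\geq C_1\sigma$ and $m\leq\eps^{-1/4}$, then $mh\leq C(\nu\nu'/h+\nu)$. Here $C_1$ is absolute.
\item The set $Y$ contains at most $2\nu\nu'$ ovals of $f$ along which $|\nabla f|\geq\eps^\sigma$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) In each nest take $t_0$ disjoint groups of $\lfloor h/t_0\rfloor$ successive ovals. The first and last ovals of a group bound an annulus. Apply Proposition \ref{cross} to these annuli, with $a=\lceil\sqrt{t_0m\nu'/\nu}\,\rceil$ and $b=\lceil t_0m/a\rceil$. We obtain a polynomial $P$ which crosses at least $m/2$ of them.

Let $O$ be an oval of a crossed group which is separated from each boundary of the annulus by more than $C\sigma$ ovals of the group. By Lemma \ref{cartan}(2), the translate $O-v$ stays in the annulus for every $v\in[-\eps,\eps]^2$, and so it is essential there. Hence $P(\cdot-v)$ has a zero on $O$. If $C_1$ is large, each crossed group contains at least $h/(2t_0)$ such ovals. Proposition \ref{bezout}, with B\'ezout's theorem for bidegrees, gives
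$$\frac{mh}{4t_0}\leq\nu'b+\nu a+1\leq C\big(\sqrt{m\nu\nu'}+\nu\big).$$
Since $\sqrt{m\nu\nu'}=\sqrt{mh}\sqrt{\nu\nu'/h}$, this implies (1).

(2) By Cauchy's estimates, $|\nabla f|\geq\eps^\sigma/2$ within distance $\eps^{3\sigma}$ of these ovals. The flow of $\nabla f/|\nabla f|^2$, for times $|t|\leq\eps^{5\sigma}$, sweeps out disjoint collars around them. On the two boundaries of a collar we have $f=\pm\eps^{5\sigma}$, so $g$ has opposite signs there. A generic small perturbation $g_1$ of $g$, of bidegree $(\nu,\nu')$, has an oval in each collar. Each such oval contains a solution of $g_1=\partial_yg_1=0$, and there are at most $2\nu\nu'$ solutions.
\end{proof}

\subsection{Division by a power of a polynomial}
Let $|p|_1$ be the sum of the moduli of the coefficients of a polynomial $p$. Given real numbers $t_1,t_2$, consider the projective transformation
$$\Psi(x,y)=\Big(\frac{x+t_2y}{1+t_1y},\frac{y}{1+t_1y}\Big).$$

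\begin{lemma}\label{division}
Let $1\leq r,\nu\leq d$. Let $q$ and $G$ be real polynomials of degrees at most $r$ and $\nu$, with $|q|_1=1$. There are $t_1,t_2\in[-1/d,1/d]$ such that the polynomials $\tilde q=(1+t_1y)^r\,q\circ\Psi$ and $\tilde G=(1+t_1y)^\nu\,G\circ\Psi$ satisfy the following. For every integer $p\geq1$ there are real polynomials $B$ and $g$ with
$$\tilde G=B\tilde q^{\,p}+g,\qquad\deg g\leq\nu,\qquad\deg_yg<pr,\qquad\sup_{\Delta(0,4)}|B|\leq d^{6\nu}|G|_1.$$
\end{lemma}
\begin{proof}
Let $q^h$ be the form of degree $r$ with $q^h(1,x,y)=q(x,y)$, and put $Q(t_1,t_2)=q^h(t_1,t_2,1)$. Choose $(t_1,t_2)$ at which $|Q|$ attains its maximum $Q_0$ on $[-1/d,1/d]^2$. By Markov's inequality for polynomials, $|\partial^\alpha Q|\leq d^{3|\alpha|}Q_0$ on this square. Since $|Q|_1=1$, we get $Q_0\geq d^{-4r}$.

We have $\tilde q(x,y)=y^rQ(t_1+1/y,\,t_2+x/y)$. Taylor's formula gives $|\tilde q(x,y)|\geq Q_0|y|^r/2\geq1$ whenever $|x|\leq4$ and $|y|\geq d^5$. Moreover $\tilde q$ has total degree $r$ and its coefficient of $y^r$ is nonzero. So Euclidean division by $\tilde q^{\,p}$ in the variable $y$ does not raise the total degree. On $\Delta(0,4)$ the quotient is
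$$B(x,y)=\frac1{2\pi i}\int_{|\eta|=d^5}\frac{\tilde G(x,\eta)}{\tilde q(x,\eta)^p}\,\frac{\mathrm d\eta}{\eta-y},$$
and $|\tilde G|\leq d^{5\nu}|G|_1$ on the contour.
\end{proof}

\section{Gaussian estimates and deep points}\label{secdeep}

\subsection{Windows and deep points}
Let $\Lambda$ be the power of $2$ with $\log d\leq\Lambda<2\log d$. A pair $(K,s)$ of powers of $2$ is \emph{admissible} if $K\leq d^4$ and $2\leq s\leq\min(K,d)/\Lambda^3$. We attach to it the parameters
$$n=\min(K,d),\qquad\rho=\frac1\Lambda\sqrt{\frac nd},\qquad k=\Big\lfloor\frac n{s\Lambda^2}\Big\rfloor,\qquad\delta=e^{-K/s},\qquad\tau=e^{-K/(s\Lambda)}.$$
Note that $\rho\geq1/d$, and that $\delta\leq e^{-\Lambda^3}$ and $\tau\leq e^{-\Lambda^2}$ are smaller than any fixed power of $1/d$.

\begin{defn}
A point of $\RP^2$, represented by $x\in S^2$, is \emph{$(K,s)$-deep} if $|F|\leq\delta^{s-1/2}$ on the ball of $\C^3$ of centre $x$ and radius $\delta$.
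\end{defn}

At such a point $F$ almost vanishes to order $s$, with precision about $e^{-K}$. In this section we fix an admissible pair and simply say \emph{deep}.

Choose a maximal $\rho/2$-separated set in $\RP^2$. For each of its points choose an orthonormal frame $(e_0,e_1,e_2)$ of $\R^3$ such that $e_0$ represents the point. The associated \emph{window} $W$ is the chart $z\mapsto[e_0+\rho z_1e_1+\rho z_2e_2]$, and we put
$$f_W(z)=F(e_0+\rho z_1e_1+\rho z_2e_2).$$
There are at most $C\rho^{-2}$ windows. Their \emph{unit squares} $[-1,1]^2$ cover $\RP^2$, and each point lies in the square $[-2,2]^2$ of at most $C$ windows.

A point $z$ of the net $\delta\Z^2\cap[-1,1]^2$ is \emph{low} for $W$ if $|f_W|\leq e^{K/\Lambda}\delta^{s-1/2}$ on $\Delta(z,\delta)$. Since $F$ is homogeneous and $(1+2\rho^2)^{d/2}\leq e^{K/\Lambda}$, every deep point of the unit square lies in $\Delta(z,\delta)$ for some low point $z$.

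We now select low points in the manner of Fekete. Let $V$ be the space of real polynomials of degree at most $k$, with the Euclidean norm of the coefficients, and let $\mathrm{ev}_z\in V^*$ be the evaluation at $z$. Choose a set $\{z_1,\dots,z_N\}$ of low points, of any cardinality, which maximizes
$$\tau^{-N}\,\|\mathrm{ev}_{z_1}\wedge\dots\wedge\mathrm{ev}_{z_N}\|,$$
and put $N_W=N$. Then $N_W\leq\dim V$, and $N_W\geq1$ if the unit square contains a deep point. By maximality, each $\mathrm{ev}_{z_i}$ is at distance at least $\tau$ from the span of the others, and the evaluation at any low point is at distance at most $\tau$ from the span of all of them. This has two consequences.
\begin{itemize}
\item[(a)] For each $i$ there is $L_i\in V$, vanishing at all the $z_{i'}$ with $i'\neq i$, such that $|L_i|_1=1$ and $|L_i(z_i)|\geq\tau^2$.
\item[(b)] If $q\in V$ vanishes at all the $z_i$ and $|q|_1=1$, then $|q|\leq2\tau$ at every deep point of the unit square.
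\end{itemize}

\subsection{The number of independent deep points}
\begin{prop}\label{gauss}
For every admissible pair $(K,s)$ and every $T\geq1$,
$$\mu_d\Big\{F:\ s^2K\sum_WN_W>\Lambda^5T\Big\}\leq\Lambda^5e^{-T}.$$
\end{prop}
\begin{proof}
Split the windows into at most $C\Lambda^4$ classes, so that the centres in each class are $\Lambda^2\rho$-separated. It is enough to prove that, for each class and each integer $N\geq1$,
\begin{equation}\label{class}
\mu_d\Big\{\sum_{W\text{ in the class}}N_W\geq N\Big\}\leq e^{-s^2KN/20}.
\end{equation}
On this event there are $N$ distinct pairs $(W_i,z_i)$ such that $z_i$ is low for $W_i$, and such that the points belonging to a same window satisfy (a). Property (a) does not involve $F$. There are at most $(C\rho^{-2}\delta^{-2})^N$ families of pairs with this property. We fix one of them and bound the probability that all its points are low.

For $|\alpha|<s$, let $\lambda_{i,\alpha}(F)$ be the coefficient of $(z-z_i)^\alpha$ in the Taylor expansion of $f_{W_i}$ at $z_i$. These are $D=Ns(s+1)/2\leq d^C$ linear forms. We construct an almost dual family.

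Let $R_{i,\alpha}$ be the Taylor polynomial at $z_i$, of degree less than $s$, of $(z-z_i)^\alpha L_i^{-s}$. Put $\varphi_{i,\alpha}=L_i^sR_{i,\alpha}$. This polynomial agrees with $(z-z_i)^\alpha$ up to order $s-1$ at $z_i$, and it vanishes to order $s$ at the other chosen points of $W_i$. Its degree is at most $s(k+1)\leq2n/\Lambda^2$. Since $|L_i|\geq\tau^2/2$ on $\Delta(z_i,\tau^3)$, Cauchy's estimates give
$$|\varphi_{i,\alpha}|_1\leq\tau^{-6s}=e^{6K/\Lambda}.$$
In the coordinates given by the frame of $W_i$, define the form
$$\Phi_{i,\alpha}(X)=X_0^d\;\varphi_{i,\alpha}\Big(\frac{X_1}{\rho X_0},\frac{X_2}{\rho X_0}\Big).$$
Then $\|\Phi_{i,\alpha}\|\leq|\Phi_{i,\alpha}|_1\leq d^{2n/\Lambda^2}e^{6K/\Lambda}\leq e^{8K/\Lambda}$. If $W_{i'}=W_i$, then $\lambda_{i',\alpha'}(\Phi_{i,\alpha})$ equals $1$ for $(i',\alpha')=(i,\alpha)$ and $0$ otherwise.

Suppose $W_{i'}\neq W_i$. The distance $\theta$ between the two centres satisfies $\Lambda^2\rho\leq\theta\leq\pi/2$. This forces $n=K$, so that $d\theta^2\geq\Lambda^2K$. On the polydisc $\Delta(0,2)$ of $W_{i'}$ we have $|X|\leq2$ and $|X_0|\leq\cos\theta+3\rho\sin\theta\leq1-\theta^2/4$. Every monomial of $\Phi_{i,\alpha}$ is divisible by $X_0^{\lceil d/2\rceil}$. Hence $|\Phi_{i,\alpha}|\leq e^{9K/\Lambda-\Lambda^2K/8}\leq e^{-K}$ on this polydisc, and $|\lambda_{i',\alpha'}(\Phi_{i,\alpha})|\leq e^{-K}$.

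It follows that the matrix $(\lambda_{i',\alpha'}(\Phi_{i,\alpha}))$ is within $1/2$ of the identity in operator norm. So the map $F\mapsto(\lambda_{i,\alpha}(F))\in\R^D$ has a right inverse of norm at most $2\sqrt D\,e^{8K/\Lambda}\leq e^{9K/\Lambda}$. The density of the Gaussian vector $(\lambda_{i,\alpha}(F))$ is therefore at most $e^{9DK/\Lambda}$.

If $z_i$ is low, then $|\lambda_{i,\alpha}(F)|\leq e^{K/\Lambda}\delta^{s-1/2-|\alpha|}$. For $s\geq2$ we have
$$\sum_{|\alpha|<s}\Big(s-\frac12-|\alpha|\Big)=\frac{s(s+1)(2s+1)}{12}\geq2+\frac{s^3}{16}.$$
Summing over the families, we bound the left-hand side of \eqref{class} by
$$\Big(C\rho^{-2}\delta^{-2}\cdot e^{Cs^2K/\Lambda}\,\delta^{2+s^3/16}\Big)^N\leq\Big(e^{Cs^2K/\Lambda-s^2K/16}\Big)^N,$$
which proves \eqref{class}.
\end{proof}

\subsection{Ovals in a window}\label{secwindow}
In this subsection $F$ is nonsingular and $\|F\|\leq d^2$. We fix $s'\in\{s,2s\}$ such that $(2K,s')$ is admissible, and we call a point \emph{shallow} if it is not $(2K,s')$-deep. We apply Section \ref{seccount} with
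$$\eps=\sqrt\delta,\qquad\sigma=8s,\qquad\text{so that }\eps^\sigma=e^{-4K}.$$
As $\eps\leq e^{-\Lambda^3/2}$, the upper bounds on $\sigma$, $\deg P$ and $m$ required there will hold automatically.

Let $W$ be a window and $f=f_W$. On $\Delta(0,\Lambda)$ we have $|f|\leq d^2(1+2\rho^2\Lambda^2)^{d/2}\leq e^{2K}$. Let $G$ be the Taylor polynomial of $f$ at $0$ of degree $\nu=\min(\Lambda K,d)\leq\Lambda n$. By Cauchy's estimates,
\begin{equation}\label{taylor}
|G|_1\leq Ce^{2K}\qquad\text{and}\qquad|f-G|\leq e^{-\Lambda K}\ \text{ on }\Delta(0,5).
\end{equation}
Let $z\in[-2,2]^2$ be a shallow point, represented by $x\in S^2$. Then $|F|>e^{-2K}$ at some point of $\C^3$ within $\delta$ of $x$. Since $C\delta/\rho\leq\eps/2$, we get
\begin{equation}\label{shallow}
\sup_{\Delta(z,\eps/2)}|f|\geq\tfrac12e^{-2K}.
\end{equation}
So $f$ is $(\eps,\sigma)$-tame at $z$, and $G$ approximates $f$ along the set of shallow points of $[-2,2]^2$.

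If moreover $s=s'=2$ and $F(x)=0$, Taylor's formula gives $e^{-3K/2}<e^{-K}|\nabla F(x)|+Cd^4e^{-2K}$. The vector $\nabla F(x)$ is orthogonal to $x$ by Euler's identity. Hence
\begin{equation}\label{gradient}
|\nabla f(z)|\geq c\rho\,|\nabla F(x)|\geq e^{-K}.
\end{equation}

\begin{lemma}\label{length}
The set of shallow points of $Z_F$ has length at most $C\Lambda n\rho$ in the unit square of any window. It has length at most $C\Lambda n(R+R^2/\rho)$ in any ball of $\RP^2$ of radius $R\geq\eps$. Here lengths are measured in $\RP^2$.
\end{lemma}
\begin{proof}
Work in a window. Let $Y$ be the set of shallow zeros of $f$ in the intersection of $[-1,1]^2$ with a square of side $r\geq\eps$. Proposition \ref{bezout}, applied to vertical lines, gives
$$\int_\R\#(Y\cap\{z_1=t\})\,\mathrm dt=\int_\R\E\,\#(Y\cap\{z_1=t+v_1\})\,\mathrm dt\leq(r+2\eps)(\nu+1).$$
The same holds for horizontal lines. So $Y$ has length at most $C\nu r$ in the coordinates of the window. To conclude, rescale by $\rho$ and note that a ball of radius $R$ meets at most $C(1+R^2/\rho^2)$ unit squares.
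\end{proof}

\begin{prop}\label{local}
Let $\Ov_W$ be the set of ovals of $Z_F$ which consist of shallow points and contain a deep point of the unit square of $W$. Put $E_W=\Lambda^6n\sqrt{N_W}$. There is a partition $\Ov_W=\Ov_W'\sqcup\Ov_W''$ such that $\#\Ov_W'\leq E_W$, the ovals of $\Ov_W''$ lie in $[-2,2]^2$, and:
\begin{enumerate}
\item every $(m,h)$-system in $\Ov_W''$ with $h\geq\Lambda s$ satisfies $mh\leq E_W$;
\item if $s=s'=2$, then $\#\Ov_W''\leq E_W$.
\end{enumerate}
The same holds if every point is declared to be deep and $N_W$ is replaced by $\dim V$.
\end{prop}
\begin{proof}
We may assume $N_W\geq1$. Put in $\Ov_W'$ the ovals which leave $[-2,2]^2$. Each of them meets, inside this square, every translate by $v$ of the four lines $(x^2-\frac94)(y^2-\frac94)=0$. By Proposition \ref{bezout} there are at most $4\nu+1$ such ovals.

Suppose first that $N_W=\dim V$. Then $\sqrt{N_W}\geq k/2$, so $\nu\leq4s\Lambda^3\sqrt{N_W}$. Let $\Ov_W''$ consist of the remaining ovals. Assertions (1) and (2) follow from \eqref{gradient} and Proposition \ref{robust}, with $g=G$ and $\nu'=\nu$. Deepness has not been used, so this also proves the last sentence of the statement.

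Suppose now that $N_W<\dim V$. Let $r$ be the least integer with $(r+1)(r+2)/2>N_W$. Then $1\leq r\leq\min(k,\sqrt{2N_W})$. Choose $q$ of degree at most $r$, with $|q|_1=1$, which vanishes at all the selected points. By (b), every oval of $\Ov_W$ contains a point where $|q|\leq2\tau$. On $\Delta(0,5)$ both $|q|$ and $|\nabla q|$ are at most $e^{Ck}\leq1/\tau$. Since $\eps=\tau^{\Lambda/2}$, the polynomial $q$ varies there by less than $\tau$ over a distance $10\eps$.

Add to $\Ov_W'$ the ovals contained in $[-2,2]^2$ on which $\max|q|>6\tau$. They meet every translate by $v$ of the curve $q^2=16\tau^2$. By Proposition \ref{bezout} there are at most $2r\nu+1$ of them. Hence $\#\Ov_W'\leq E_W$.

Let $\Ov_W''$ consist of the remaining ovals, on which $|q|\leq6\tau$. Apply Lemma \ref{division} with $p=s\Lambda^4$. Put $\tilde f=(1+t_1y)^\nu f\circ\Psi$, and let $Y$ be the preimage under $\Psi$ of the union of the ovals of $\Ov_W''$. On $\Delta(0,4)$ the map $\Psi$ is within $C/d$ of the identity in $C^1$ norm, and the factors $|1+t_1y|^\nu$ and $|1+t_1y|^r$ lie between $e^{-5}$ and $e^5$. So $Y\subset[-3,3]^2$, and by \eqref{shallow} the function $\tilde f$ is $(\eps,\sigma)$-tame at the points of $Y$.

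For $z\in Y$ we have $|\tilde q|\leq C\tau\leq\sqrt\tau$ on $\Delta(z,2\eps)$. On this polydisc, \eqref{taylor} gives
$$|\tilde f-g|\leq|\tilde f-\tilde G|+|B|\,|\tilde q|^p\leq Ce^{-\Lambda K}+e^{7\Lambda^2K}e^{-\Lambda^3K/2}\leq\eps^{M\sigma}.$$
On $\Delta(0,4)$ we have $|g|\leq|\tilde G|+|B||\tilde q|^p\leq e^{C\Lambda^3K}\leq\exp(\eps^{-1/2})$, because $K\leq d^4$. Thus $g$ approximates $\tilde f$ along $Y$. Assertions (1) and (2) follow from \eqref{gradient} and Proposition \ref{robust}, now with $\nu'=\min(\nu,pr)\leq2s\Lambda^4\sqrt{N_W}$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{secproof}
We begin with the tail estimate for $w$.

\begin{thm}\label{tail}
Let $K_0$ be a power of $2$ with $\Lambda^4\leq K_0\leq d$. Then
$$\mu_d\big\{F:\ w(Z_F)^2>\Lambda^{22}dK_0\big\}\leq e^{-dK_0^2}.$$
\end{thm}
\begin{proof}
Put $T=2dK_0^2$. There are at most $C\Lambda^2$ admissible pairs, and $\mu_d\{\|F\|>d^2\}\leq e^{-cd^4}$. By Proposition \ref{gauss}, outside an event of probability at most $e^{-dK_0^2}$, the form $F$ is nonsingular, $\|F\|\leq d^2$, and
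\begin{equation}\label{budget}
s^2K\sum_WN_W\leq\Lambda^5T
\end{equation}
for all admissible pairs. Fix such an $F$ and an $(m,h)$-system of $Z_F$. We must show that $mh^2\leq\Lambda^{22}dK_0$.

Let $s_*$ be the largest power of $2$ not exceeding $\max(2,h/\Lambda^3)$. Define
$$K_j=2^jK_0,\qquad s_j=\min(s_*,K_j/\Lambda^3)\qquad(0\leq j\leq J),$$
where $J\leq6\Lambda$ is the last index with $K_J\leq d^4$. These pairs are admissible, because $h\leq d$, and $s_{j+1}\in\{s_j,2s_j\}$. We give the index $j$ to the associated parameters.

For $j\geq1$, call a point \emph{$j$-deep} if it is $(K_j,s_j)$-deep. Declare every point to be $0$-deep, and put $N_W=\dim V$ for the windows of index $0$. Inequality \eqref{budget} still holds with this convention, since $s_0^2K_0\cdot C\rho_0^{-2}k_0^2\leq CT$. There are no $J$-deep points, by \eqref{budget} and because $K_J>\Lambda^5T$.

The \emph{level} of a point is the largest $j$ for which it is $j$-deep. The level of an oval is the largest level of its points. An oval of level $j$ contains a $j$-deep point, and all its points are shallow in the sense of Section \ref{secwindow} for $(K,s,s')=(K_j,s_j,s_{j+1})$. Call $j$ \emph{large} if $K_j\geq h/\Lambda^6$, and \emph{small} otherwise. One of the following two cases occurs.

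\medskip\noindent\emph{First case: at least $m/2$ nests have at least $h/2$ ovals of large level.}
There is then one large $j$ such that at least $cm/\Lambda$ nests have at least $ch/\Lambda$ ovals of level $j$. Each of these ovals belongs to $\Ov_W$ for some window $W$ of index $j$. We claim that
\begin{equation}\label{firstcase}
mh\leq C\Lambda^2\sum_WE_W.
\end{equation}
This follows from $\#\Ov_W'\leq E_W$ if, in half of these nests, half of the ovals of level $j$ belong to $\bigcup_W\Ov_W'$.

Otherwise, at least $cm/\Lambda$ nests have at least $ch/\Lambda$ ovals in $\bigcup_W\Ov_W''$. In one nest these ovals surround a common point. This point lies in the square $[-2,2]^2$ of every window concerned, so at most $C$ windows are concerned. Hence each such nest has $h'=\lceil ch/\Lambda\rceil$ ovals in a single set $\Ov_W''$. If $h\geq2\Lambda^3$, then $s_j\leq h/\Lambda^3$, so $h'\geq\Lambda s_j$ and Proposition \ref{local}(1) gives \eqref{firstcase}. If $h<2\Lambda^3$, then $s_j=s_{j+1}=2$ and Proposition \ref{local}(2) gives \eqref{firstcase}.

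We have $n_j^2\rho_j^{-2}\leq\Lambda^2dK_j$. The Cauchy--Schwarz inequality and \eqref{budget} give
$$mh\leq C\Lambda^8n_j\Big(\rho_j^{-2}\sum_WN_W\Big)^{1/2}\leq C\Lambda^{12}\frac{\sqrt{dT}}{s_j}.$$
Since $j$ is large, $s_j\geq h/\Lambda^9$. Therefore $mh^2\leq C\Lambda^{21}dK_0$.

\medskip\noindent\emph{Second case: at least $m/2$ nests have at least $h/2$ ovals of small level.}
For every small $j$ we have $n_j=K_j$ and $s_j=K_j/\Lambda^3$, and $\eps=e^{-\Lambda^3/2}$ does not depend on $j$. Let $Z_j$ be the set of points of $Z_F$ of level $j$. It is covered by the unit squares of the windows of index $j$ with $N_W\geq1$. By Lemma \ref{length} and \eqref{budget},
\begin{equation}\label{total}
\length(Z_j)\leq C\Lambda K_j\rho_j\sum_WN_W\leq C\Lambda^{12}\rho_jT/K_j^2.
\end{equation}

Let $\mathcal N$ be one of these nests, and let $x$ be a point inside its innermost oval. Suppose that an oval of $\mathcal N$ of small level meets the ball of radius $\eps$ around $x$, at a point $z$ of level $j$. In a window of index $j$ whose unit square contains $z$, the function $f_W$ is $(\sqrt\eps,16s_j)$-tame at $z$, and the ball lies in $z+[-\sqrt\eps,\sqrt\eps]^2$. By Lemma \ref{cartan}(2), at most $Cs_j\leq h/4$ ovals of $\mathcal N$ meet the ball. So, in any case, at least $h/4$ ovals of $\mathcal N$ of small level avoid it.

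Every line through $x$ meets each oval $O$ of $\mathcal N$. Projecting from $x$, we get $\int_O\mathrm dl/\sin r\geq\pi$, where $r$ is the distance to $x$ and $\mathrm dl$ is the length element. Hence $\int_O\mathrm dl/r\geq2$, and
$$\frac h2\leq\sum_{j\text{ small}}\ \int_{Z_j\cap\mathcal N\cap\{r\geq\eps\}}\frac{\mathrm dl}r.$$
Put $R_j=\rho_jh/(\Lambda^3K_j)$. We apply Lemma \ref{length} on dyadic annuli around $x$. The regions $\eps\leq r\leq R_j$ contribute at most
$$\sum_{j\text{ small}}C\Lambda K_j\Big(\Lambda^3+\frac{R_j}{\rho_j}\Big)\leq\frac{Ch}\Lambda\leq\frac h4.$$
Consequently $h/4\leq\sum_{j\text{ small}}\length(Z_j\cap\mathcal N)/R_j$. The nests are disjoint, so we can sum over them. With \eqref{total} we obtain
$$\frac{mh}8\leq\sum_{j\text{ small}}\frac{C\Lambda^{15}T}{hK_j}\leq\frac{C\Lambda^{15}dK_0}h.$$
In both cases $mh^2\leq\Lambda^{22}dK_0$.
\end{proof}

The lower bound is a barrier argument, carried out on the decomposition into spherical harmonics which is used in \cite{dl}.

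\begin{prop}\label{lower}
Let $S$ be a real scheme of the same parity as $d$, and let $k$ be the degree given by Proposition \ref{model}. If $k\leq d/2$, then
$$\mu_d\{F:\ Z_F\text{ has scheme }S\}\geq\exp\big(-C(k^2+d\log d)^2/d\big).$$
\end{prop}
\begin{proof}
Let $Y_{l,i}$ be the spherical harmonics, orthonormal for the uniform probability on $S^2$. The covariance of $F$ on $S^2$ is $\langle x,y\rangle^d$. Hence $F=\sum a_l\,\xi_{l,i}Y_{l,i}$ on $S^2$, where $l\leq d$ has the parity of $d$ and the $\xi_{l,i}$ are independent standard Gaussian variables. Here $a_l^2=\int_0^1t^dP_l(t)\,\mathrm dt$, with $P_l$ the Legendre polynomial. The first of these numbers is $1/(d+1)$ or $1/(d+2)$, and
$$a_{l+2}^2/a_l^2=(d-l)/(d+l+3).$$
So $a_l$ decreases, $a_l\leq Ce^{-cl^2/d}$ for all $l$, and $a_k\geq d^{-1}e^{-Ck^2/d}$.

Let $G=\sum G_{l,i}Y_{l,i}$ be given by Proposition \ref{model}, and put $\eta=a_k/2$. Then $|\eta G_{l,i}/a_l|\leq1$ for all $l,i$. Let $L=C'(k+\sqrt{d\log d})$, with $C'$ large. There are at most $Cd^2$ harmonics, each of $C^1$ norm at most $Cd^2$. By Markov's inequality, with probability at least $1/2$, the part of $F$ with $l>L$ has $C^1$ norm at most $\eta/d$.

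Independently of this, the inequalities $|\xi_{l,i}-\eta G_{l,i}/a_l|\leq\eta d^{-5}$ hold for all $l\leq L$ with probability at least $(c\eta d^{-5})^{(L+1)^2}$. When both events occur, $\|F/\eta-G\|_{C^1}\leq C/d$, and so $Z_F$ has scheme $S$. The bound follows because $\log(1/\eta)\leq C(k^2/d+\log d)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Choose $S\in\mathcal S$ with $\deg S=\ell$. By Proposition \ref{nests}, $w(S)\leq C\ell$. So the degree in Proposition \ref{model} satisfies $k\leq C\ell\log^2d\leq d/2$, and Proposition \ref{lower} gives the lower bound $\exp(-C\ell^4\log^8d/d)$.

For the upper bound we may assume $\ell\leq d$, since otherwise the probability is zero. If the scheme of $Z_F$ belongs to $\mathcal S$, then $w(Z_F)\leq Cd$ by Proposition \ref{nests}, and hence $w(Z_F)\geq c\ell/\Lambda^2$ by Proposition \ref{model}. Let $K_0$ be the largest power of $2$ with $\Lambda^{22}dK_0<(c\ell/\Lambda^2)^2$. If $A$ is large enough, then $\Lambda^4\leq K_0\leq d$. By Theorem \ref{tail}, the probability is at most
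$$e^{-dK_0^2}\leq\exp\big(-c\,\ell^4/(d\Lambda^{52})\big).\qedhere$$
\end{proof}

\begin{thebibliography}{99}
\bibitem{anc} M. Ancona. Random real branched coverings of the projective line. arXiv preprint, January 2020.
\bibitem{anc2} M. Ancona. Exponential rarefaction of maximal real algebraic hypersurfaces. arXiv:2009.11951.
\bibitem{anc3} M. Ancona. On the topology of random real complete intersections. arXiv:2109.13538.
\bibitem{arn} V. I. Arnold. On the arrangement of ovals of real plane algebraic curves, involutions of four-dimensional smooth manifolds, and the arithmetic of integral quadratic forms. \emph{Funct. Anal. Appl.} 5 (1971).
\bibitem{bk} T. Bayraktar and A. U. \"O. Ki\c{s}isel. On nests and large components of random real algebraic curves. arXiv:2604.18350.
\bibitem{bkl} P. Breiding, H. Keneshlou and A. Lerario. Quantitative singularity theory for random polynomials. arXiv:1909.11052.
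\bibitem{dl} D. N. Diatta and A. Lerario. Low degree approximation of random polynomials. arXiv:1812.10137.
\bibitem{gwexp} D. Gayet and J.-Y. Welschinger. Exponential rarefaction of real curves with many components. \emph{Publ. Math. IH\'ES} 113 (2011).
\bibitem{gwlow} D. Gayet and J.-Y. Welschinger. Lower estimates for the expected Betti numbers of random real hypersurfaces. \emph{J. London Math. Soc.} 90 (2014).
\bibitem{guth} L. Guth. Minimax problems related to cup powers and Steenrod squares. arXiv:math/0702066.
\bibitem{ko} E. Kostlan. On the distribution of roots of random polynomials. In \emph{From Topology to Computation: Proceedings of the Smalefest}, Springer, 1993.
\bibitem{ll} A. Lerario and E. Lundberg. Statistics on Hilbert's sixteenth problem. arXiv:1212.3823.
\bibitem{ls} A. Lerario and M. Stecconi. What is the degree of a smooth hypersurface? arXiv:2010.14553.
\bibitem{ns} F. Nazarov and M. Sodin. On the number of nodal domains of random spherical harmonics. \emph{Amer. J. Math.} 131 (2009).
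\bibitem{ok} S. Yu. Orevkov and V. M. Kharlamov. Asymptotic growth of the number of classes of real plane algebraic curves when the degree increases. arXiv:math/0002213.
\bibitem{sw} P. Sarnak and I. Wigman. Topologies of nodal sets of random band-limited functions. \emph{Comm. Pure Appl. Math.} 72 (2019).
\bibitem{st} A. H. Stone and J. W. Tukey. Generalized ``sandwich'' theorems. \emph{Duke Math. J.} 9 (1942).
\bibitem{val} L. G. Valiant. Universality considerations in VLSI circuits. \emph{IEEE Trans. Comput.} 30 (1981).
\bibitem{wil} G. Wilson. Hilbert's sixteenth problem. \emph{Topology} 17 (1978).
\end{thebibliography}
\end{document}
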